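\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sc}{\mathrm R}
\newcommand{\I}{\mathrm I}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Ricci flow coming out of Alexandrov spaces]{Ricci flow coming out of Alexandrov spaces\\ with curvature operator bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

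\begin{abstract}
We study compact Alexandrov spaces without boundary whose regular points form a smooth Riemannian manifold with curvature operator, or complex sectional curvature, bounded from below. Nothing is assumed about the structure of the singular set, or about the rate at which the space approaches its tangent cones. We prove that a smooth Ricci flow with a lower bound of the same kind comes out of such a space if and only if its iterated spaces of directions of dimension at least two are simply connected. We deduce sphere theorems for singular spaces, and the existence of expanding solitons coming out of cones with singular links.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $(X,d)$ be a compact $n$-dimensional Alexandrov space without boundary. Blowing $X$ up at a point $p$ gives a unique tangent cone $T_pX$, the Euclidean cone $C(\Sigma_p)$ over the space of directions $\Sigma_p$ \cite{BGP}. The latter is again an Alexandrov space, and repeating the construction gives the \emph{iterated spaces of directions} of $X$. The point $p$ is \emph{regular} if $T_pX=\R^n$, and \emph{singular} otherwise. The set $X_\reg$ of regular points has full measure.

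Schulze and Simon \cite{SS} showed that an expanding soliton comes out of the asymptotic cone of every complete manifold with bounded non-negative curvature operator and maximal volume growth. A Ricci flow also comes out of every compact non-collapsed limit of manifolds with curvature operator bounded below \cite{BCW}. In both results a smooth approximation of the singular space is part of the hypothesis. We ask which singular spaces can be flowed when no approximation is given, and answer this for spaces whose regular part is smooth.

{\bf Notation:} $\cC$ is either the cone of non-negative curvature operators, or the cone of curvature operators with non-negative complex sectional curvature. $\I$ is the curvature operator of the unit sphere. For a Riemannian metric we put
\[ \ell:=\min\{a\ge0:\ \Rm+a\I\in\cC\}. \]
In both cases $\sec\ge-\ell$.

\begin{defi}
$X$ has \emph{smooth regular part} if every regular point has a neighbourhood isometric to an open subset of a smooth Riemannian manifold. Then $X_\reg$ is open, and we denote its Riemannian metric by $g_0$.
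\end{defi}

\begin{theo}\label{main}
Let $X$ be a compact Alexandrov space without boundary, of dimension $n\ge3$ and curvature $\ge-1$, with $\cH^n(B(p,r))\ge vr^n>0$ for all $p\in X$ and $0<r\le1$. Assume that $X$ has smooth regular part and that $\Rm(g_0)-\kappa\I\in\cC$ for some $\kappa\ge-1$. The following are equivalent.
\begin{itemize}
\item[(i)] Every iterated space of directions of $X$ of dimension at least two is simply connected.
\item[(ii)] $X$ is a Gromov--Hausdorff limit of closed Riemannian $n$-manifolds with a uniform lower bound on the sectional curvature.
\item[(iii)] $X$ carries a smooth structure and a Ricci flow $(g(t))_{t\in(0,T]}$ such that
\begin{itemize}
\item[(a)] $\Rm(g(t))-\kappa\I\in\cC$ if $\kappa\ge0$, and $\Rm(g(t))-C\kappa\I\in\cC$ if $\kappa<0$,
\item[(b)] $|\Rm(g(t))|\le C/t$,
\item[(c)] $d-C\sqrt t\le d_{g(t)}\le e^{Ct}d$,
\item[(d)] $g(t)\to g_0$ locally smoothly on $X_\reg$ as $t\searrow0$.
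\end{itemize}
Here $T>0$ and $C$ depend only on $n$ and $v$.
\end{itemize}
\end{theo}

\begin{rema}
The implication (iii)$\Rightarrow$(ii) is clear, and (ii)$\Rightarrow$(i) is due to Kapovitch \cite{Ka}. What we prove is (i)$\Rightarrow$(iii). A lower bound on the sectional curvature alone is not enough: the spherical suspension of $\mathbb{CP}^2$ has smooth regular part and satisfies (i), but is not a manifold. Nor can (i) be replaced by the assumption that $X$ is a topological manifold, as the double suspension of the Poincar\'e sphere shows.
\end{rema}

The theorem applies to Euclidean, spherical and hyperbolic polyhedral Alexandrov spaces. It applies to Alexandrov spaces which are stratified spaces of any depth (see \cite{BKMR}), provided that the curvature condition holds on the top stratum and the other strata consist of singular points. It also allows singular sets with no stratification at all.

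\begin{coro}\label{sphere}
Let $X$ be as in Theorem \ref{main}, with $\kappa=0$, and assume {\rm(i)}. Then $X$ is homeomorphic to a closed Riemannian manifold with $\Rm\in\cC$. If $\Rm(g_0)$ lies in the interior of $\cC$ at one point, then $X$ is homeomorphic to a spherical space form. This is the case if $X_\reg$ has positive curvature operator or is pointwise strictly $1/4$-pinched.
\end{coro}

\begin{coro}\label{soliton}
Let $X$ be as in Theorem \ref{main}, with curvature operator at least one on $X_\reg$. Assume that $X$ is simply connected and satisfies {\rm(i)}. Then a unique expanding gradient soliton with bounded non-negative curvature operator comes out of $C(X)$.
\end{coro}

The main analytic step is Proposition \ref{removal}. It says that a lower curvature bound for a flow extends across a closed set $Z$ along which the initial space is close to one cone. If $Z$ has codimension three or more, an $L^1$ estimate for $\ell$ suffices. Codimension two is critical: there the evolution inequality for $\ell$ does not exclude a defect of size $1/(t|\log t|)$ near $Z$. We exclude it by showing that such a defect would force the volume ratios of the initial space to change by a comparable amount at every scale. These changes have a finite sum.

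\section{Previous results and structure of the paper}

Ricci flows coming out of non-collapsed limit spaces were constructed by Simon \cite{Si}, by Simon and Topping \cite{ST}, and by Bamler, Cabezas-Rivas and Wilking \cite{BCW}. Richard \cite{Ri} treated Alexandrov surfaces. Deruelle \cite{De} constructed expanders coming out of cones with smooth, simply connected links of curvature operator at least one. Gianniotis and Schulze \cite{GS} flowed spaces with isolated singularities modelled on such cones, and Lavoyer \cite{La} flowed spaces with such singularities along a curve. These two papers prescribe the asymptotics at the singular set. They do not assume a lower curvature bound, so they are not special cases of Theorem \ref{main}.

The closest earlier work concerns Petrunin's smoothing conjecture \cite{Pe} for non-negatively curved polyhedral spaces. It was proved in dimension three in \cite{LMPS}, and recently in all dimensions by Bamler and Cabezas-Rivas \cite{BC}; we know the latter work only from the account in \cite{FLS}. In a polyhedral space every point has an exactly conical neighbourhood, and the singularities of codimension two are exact products. Neither holds in our setting. The conjecture also allows orbifolds when (i) fails, and asks for a finer curvature condition. We do not address these two points.

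We use the following results. Write $\Box=\partial_t-\Delta_{g(t)}$ and $d_t=d_{g(t)}$, and let $\Sc$ be the scalar curvature.

\begin{itemize}
\item[(F1)] \cite[\S2, Theorems 2 and 5]{BCW} Along Ricci flow, $\Box\ell\le\Sc\,\ell+C(n)\ell^2$ in the sense of distributions. Let $U$ be an open set in a Riemannian manifold whose $r$-neighbourhood is relatively compact and has $\ell\le r^{-2}$, and let $\vol B(x,r)\ge vr^n$ for $x\in U$. Then there is a Ricci flow on $U\times[0,\tau r^2]$ starting from the given metric, with $\ell\le Cr^{-2}$ and $|\Rm|\le C/t$. Here $\tau,C$ depend on $n,v$. If $U$ is complete with bounded curvature and $\ell\le L\le r^{-2}$, then the flow may be taken complete, with $\ell\le CL$.

\item[(F2)] \cite{Si,Ho,ST} If $\Ric\ge-L$ and $|\Rm|\le A/t$, then locally
\[ d_s-C(\sqrt t-\sqrt s)\le d_t\le e^{L(t-s)}d_s\qquad(s\le t). \]
The limit $d_0=\lim_{t\searrow0}d_t$ is a metric inducing the manifold topology, and lower volume bounds persist for a definite time. Also, a metric with $|\Rm|\le r^{-2}$ can be flowed for a time $c(n)r^2$, with $|\Rm|\le C(n)r^{-2}$, on the set of points whose $r$-ball is relatively compact.

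\item[(F3)] \cite[Theorem 1.1]{FLS} Consider two complete Ricci flows on $(0,T]$ with $\sec\ge0$ and $t|\Rm|$ bounded. Any isometry between their initial distances is a smooth isometry between the flows.

\item[(F4)] \cite{DSS1} In the situation of (F2), suppose that a ball around $x$ of fixed radius is relatively compact for all $t>0$, and that near $x$ the metric $d_0$ is isometric to a smooth Riemannian metric. Then near $x$ the flow extends smoothly to $t=0$.

\item[(F5)] \cite{De}, \cite[Theorem 1.3]{CLL} If $\gamma$ is a metric on $S^m$, $m\ge2$, with $\Rm(\gamma)-\I\in\cC$, then $C(S^m,\gamma)$ is the asymptotic cone of an expanding gradient soliton with $\Rm\in\cC$. Such a soliton has bounded curvature.

\item[(F6)] \cite[Theorem 1.2]{CLL} Let $n\ge3$, and let $h(t)$, $t\in[0,T]$, $T\le1$, be a complete Ricci flow with $\ell\le1$, $|\Rm|\le A/t$ and injectivity radius at least $\sqrt{t/A}$. If $\de=\|g-h(0)\|_{L^\infty}$ is small in terms of $n,A$, then the Ricci--DeTurck flow from $g$ with background $h(t)$ exists up to time $T$ and stays within $C(n,A)\de$ of $h(t)$ in $L^\infty$. It is unique among solutions uniformly close to $h(t)$.
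\end{itemize}

Note that \cite{FLS} and \cite{CLL} are recent preprints. We also use without comment Shi's derivative estimates, Hamilton's compactness theorem \cite{Ha} and its local form, and the continuity of volume under non-collapsed convergence with a lower curvature bound \cite{BGP}.

Several techniques are borrowed. The $L^1$ method for $\ell$ is from \cite{BCW}, and Section \ref{local} contains variants of the local maximum principles of \cite{LT}. The tensor $g+2t\Ric-\nabla^2u$ was used for flows coming out of cones in \cite{DSS2,CLP}. Continuing a flow on shrinking domains is the method of \cite{Ho,ST}.

\smallskip
{\bf Structure of the paper:} Section \ref{notation} introduces flows lying over a singular space, and Section \ref{local} proves local estimates for them. Section \ref{removing} contains the removable singularity result. In Section \ref{rescaling} we blow up at a generic point of the set where $X$ has not yet been smoothed, and find a flow coming out of the tangent cone. In Section \ref{existence} we glue this flow in and prove the results above. The appendices contain a local uniqueness estimate and the gluing lemma.

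\section{Notation}\label{notation}

Below, $X$ is a complete $n$-dimensional Alexandrov space with the curvature and volume bounds of Theorem \ref{main}. Manifolds $M$ have no boundary and may be incomplete. They come with a Borel map $\pi:M\to X$, and $x$ lies \emph{over} $W$ if $\pi x\in W$. Functions on $X$ are viewed as functions on $M$ through $\pi$. We write $B(W,r)$ for the $r$-neighbourhood of $W$, and $B_t$, $\vol_t$ for balls and volumes of $g(t)$.

A \emph{model flow} is a complete Ricci flow on $(0,T]$ with $\ell=0$, with $t|\Rm|$ bounded, and with asymptotic volume ratio at least $v$. By \cite{SS}, or by (F1), (F2), scaling and uniqueness \cite{CZ}, it extends to all positive times, and
\begin{equation}\label{model}
|\Rm|\le A_0/t,\qquad \vol_tB_t(x,\sqrt t)\ge t^{n/2}/A_0,\qquad d_0-A_0\sqrt t\le d_t\le d_0
\end{equation}
for some $A_0=A_0(n,v)\ge1$. Every sequence of pointed model flows has a subsequence which converges, together with the initial spaces. We fix $A:=2A_0$.

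\begin{defi}
Let $W\subset X$ be open. We call $(M,g,\pi)$ an \emph{$e$-approximation} of $W$ if every point of $W$ is within $e$ of $\pi(M)$ and the following holds whenever $B(\pi x,2r)\subset W$. The ball $B_g(x,r)$ is relatively compact, and $|d_g(x,x')-d(\pi x,\pi x')|\le e$ as soon as one of these two distances is less than $r$.

A sequence \emph{converges to $W$} if it consists of $o(1)$-approximations of each open $W'\Subset W$. The set $W$ is \emph{$L$-smoothable} if each open $W'\Subset W$ has, for every $e>0$, an $e$-approximation with $\ell\le L+e$ over $W'$.
\end{defi}

By subdividing paths, it is enough to check convergence for $r$ below a fixed bound.

\begin{defi}
Let $J=(0,T]$ or $J=[s,T]$ with $s>0$. A Ricci flow $(M,g(t))_{t\in J}$ with a fixed map $\pi$ is an \emph{$A$-flow over $W$} if for all $t\in J$, and all $x$ with $d(\pi x,W)\le A\sqrt t$:
\begin{itemize}
\item[(A1)] every point of $W$ is within $A\sqrt t$ of $\pi(M)$;
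\item[(A2)] $B_t(x,20A\sqrt t)$ is relatively compact, $|\Rm|\le A/t$ on it, and $\vol_tB_t(x,\sqrt t)\ge t^{n/2}/A$;
\item[(A3)] $|d_t(x,x')-d(\pi x,\pi x')|\le A\sqrt t$ if one of these distances is less than $10A\sqrt t$.
\end{itemize}
If $J=(0,T]$, the flow \emph{attains} an open set $W'\subset W$ if $\ell$ is bounded, uniformly in $t$, over each compact subset of $W'$, and $g(t)$ converges to $W'$ as $t\searrow0$. It does so \emph{with bound $L$} if $\limsup_{t\searrow0}\ell\le L$ uniformly over compact subsets.
\end{defi}

Cut paths into pieces of length about $5A\sqrt t$, and cover sets by balls of radius $\sqrt t$. This shows that over balls well inside $W$, and for $S\subset W$,
\begin{equation}\label{coarse}
\tfrac12d-C\sqrt t\le d_t\le2d+C\sqrt t,\qquad \vol_t(\pi^{-1}S)\le C\,\cH^n(B(S,\sqrt t)).
\end{equation}
If $J=(0,T]$, it follows that $\pi$ is continuous over the interior of $W$. Along a sequence of $A$-flows whose time intervals exhaust $(0,T]$, the maps $\pi$ are asymptotically equicontinuous. So if the base spaces converge, a subsequence converges to an $A$-flow over any region lying well inside the limit of the domains. The limit is complete if the domains exhaust the limit space.

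\begin{rema}\label{limits}
Suppose that $\ell\le Cr^{-2}$ and $|\Rm|\le C/t$ over $B(p,r)$, and that the flow either attains this ball or starts at time zero from an $e$-approximation of it. By (F2), $g(t)$ is then an $(e+C\sqrt t)$-approximation of $B(p,r/2)$ for $t\le cr^2$, with $e=0$ in the first case. Hence a limit of such flows with $e\to0$ attains the smaller ball.
\end{rema}

\begin{lemm}\label{identify}
Let $W$ be open, and let $Z$ be closed with $\cH^n(Z)=0$. If an $A$-flow over $W$ attains $W\setminus Z$, and $\ell$ is bounded over compact subsets of $W$, then the flow attains $W$.
\end{lemm}

\begin{proof}
By (F2), (A1) and \eqref{coarse}, $\pi$ is a locally bi-Lipschitz homeomorphism from $(\pi^{-1}W,d_0)$ to $W$. It is a local isometry away from $Z$. Both spaces locally have curvature bounded below. By volume comparison and Fubini's theorem, almost every pair of nearby points in either space is joined by a geodesic which spends zero time in the exceptional null set. Both $\pi$ and $\pi^{-1}$ preserve the lengths of such geodesics. So $\pi$ is a local isometry everywhere.
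\end{proof}

\section{Local estimates}\label{local}

Let $D$ be a Borel pseudometric on $M$ and let $B=B_D(x_0,\varrho)$ be relatively compact. A Ricci flow on $(0,T]$ is \emph{controlled on $B$} if there is $A'$ such that, for all $x\in B$ and $t\le\varrho^2$:
\begin{itemize}
\item $B_t(x,\sqrt t)$ is relatively compact, lies in $B_D(x,A'\sqrt t)$, has volume at least $t^{n/2}/A'$, and $|\Rm|\le A'/t$ on it;
\item $\vol_t(B\cap B_D(x,r))\le A'r^n$ for $r\ge\sqrt t$.
\end{itemize}
For flows on $[s,T]$ we require in addition the bounds $|\nabla^k\Rm|\le C_kt^{-1-k/2}$, which otherwise follow from Shi's estimates. Away from the boundary of their domains, $A$-flows are controlled with $D=d(\pi\,\cdot,\pi\,\cdot)$, and the flows of (F1) are controlled with $D=d_{g(0)}$.

In this section the flow is controlled on $B$, we write $d=D(x_0,\cdot)$, and $N\ge1$ is arbitrary. Constants depend on $n$, $N$ and the control constants.

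\begin{lemm}\label{weight}
Let $b>0$, and let $r\le c(b)\varrho$. For $t\le r^2$ there is a smooth function $\sigma$ on a neighbourhood of $\{d\le0.9\varrho\}$ with
\[ |\sigma-d|\le C\sqrt t,\qquad|\nabla\sigma|\le C,\qquad|\partial_t\sigma|+|\nabla^2\sigma|\le C/\sqrt t. \]
There is also a smooth $\varphi$, supported in $B$, with $0\le\varphi\le Ce^{-d/r}$, with $\varphi\ge C^{-1}e^{-d/r}$ on $\{d\le\varrho/2\}$, and with
\begin{equation}\label{phi}
\partial_t\varphi+(\Delta\varphi)_++b\frac{|\nabla\varphi|^2}{\varphi}\le\frac{C(b)}{r\sqrt t}\,\varphi+\frac{C(b)}{\varrho^2}\Big(\frac t{\varrho^2}\Big)^N.
\end{equation}
\end{lemm}

\begin{proof}
Take $\varrho=1$. At dyadic times $t_j$, average $d$ with a partition of unity at scale $\sqrt{t_j}$ for $g(t_j)$. Interpolating in time gives $\sigma$.

Let $H$ be smooth and convex, with $H=0$ on $(-\infty,0]$ and $H'=1$ on $[1,\infty)$. Put
\[ \xi=(\sigma-\tfrac34+t^{1/4})/\sqrt t,\qquad\varphi_0=\exp(-\sigma/r-H(\xi)). \]
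Since $H''\ge0$ and $0\le H'\le1$, the left side of \eqref{phi} for $\varphi_0$ is at most
\[ \varphi_0\Big(\frac C{r\sqrt t}+H'(\xi)\Big(\frac Ct+\frac\xi{2t}-\frac1{4t^{5/4}}\Big)\Big). \]
For small $t$ the inner bracket is negative where $\xi\le t^{-1/4}/4$. Elsewhere $\varphi_0$ and its derivatives are $O(t^N)$ for every $N$, and this region contains $\{\sigma\ge3/4\}$. Take $\varphi=\chi(\sigma)^2\varphi_0$, where $\chi$ cuts off between $3/4$ and $4/5$.
\end{proof}

In the rest of this section the time interval is $(0,T]$.

\begin{lemm}\label{sub}
Let $0\le w\le Q/t$ be locally Lipschitz with $\Box w\le(\Sc+a(t))w$ on $B$, where $0\le a(t)\le C/t$. For $2s\le t\le\varrho^2$,
\[ w(x_0,t)\le Ce^{\int_s^ta}\;t^{-n/2}\int_Bw(\cdot,s)\,e^{-d/\sqrt t}\,d\!\vol_s+\frac{CQ}t\Big(\frac t{\varrho^2}\Big)^N. \]
\end{lemm}

\begin{proof}
We may assume $t\le c^2\varrho^2$, and take $\varphi$ with $r=\sqrt t$. The volume form evolves by $-\Sc$, so
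\begin{equation}\label{mass}
\frac d{dt'}\int w\varphi=\int(\Box w-\Sc w)\varphi+\int w\,(\partial_{t'}+\Delta)\varphi .
\end{equation}
Apply Gronwall's inequality from time $s$. The coefficient $C/(r\sqrt{t'})$ has bounded integral. The last term of \eqref{phi} is amplified by at most $C(t/t')^C$, which is absorbed by increasing $N$. This bounds $\int w\varphi$ on $[t/2,t]$. The parabolic mean value inequality at scale $\sqrt t$ finishes the proof.
\end{proof}

\begin{lemm}\label{ell}
Suppose that on $B$ the function $\ell$ is bounded and $t\ell\le Q\le C$. Suppose also that $\limsup_{s\searrow0}\int_{B_D(x,r)}\ell\,d\!\vol_s\le Lr^n$ whenever $d(x)+r<\varrho$, where $L\varrho^2\le1$. Then
\[ \ell\le CL+\frac{CQ}t\Big(\frac t{\varrho^2}\Big)^N\qquad\text{for }d\le\varrho/4,\ t\le\varrho^2. \]
\end{lemm}

\begin{proof}
Take $\varrho=1$. Choose $(x,t)$ at which $(1-d)^2\ell$ is at least half of its supremum, and put $\rho=(1-d(x))/2$. On $B_D(x,\rho)\times(0,t]$ we have $\ell\le8\ell(x,t)\le C/t$. By (F1), Lemma \ref{sub} applies there with $\int_0^ta\le C$. Letting $s\to0$ gives $\ell(x,t)\le CL+C\rho^{-2}$. Hence $\ell\le C$ on $\{d\le1/2\}$. Now apply Lemma \ref{sub} again, with $a=C$.
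\end{proof}

\begin{coro}\label{selfimprove}
Let $X$ be as in Theorem \ref{main}. There is $C_1(n,v)\ge1$ such that an $A$-flow which attains an open subset of $X$ does so with bound $L_0:=C_1\max(-\kappa,0)$.
\end{coro}

\begin{proof}
By (F4) the flow is smooth up to time zero over the regular points. The singular set is closed and null, so by \eqref{coarse} small neighbourhoods of it have small volume for small $t$. Thus Lemma \ref{ell} applies on small balls with $L=C\max(-\kappa,0)$.
\end{proof}

If $\Box u=0$, then $\nabla^2u$ solves the Lichnerowicz heat equation $(\nabla_t-\Delta)S=2\Rm(S)$, and so does $g+2t\Ric$. Let $S$ be a solution with eigenvalues $S_1\ge\dots\ge S_n$, and let $K_{ij}$ be the sectional curvatures in an eigenbasis. The diagonal entries of $\Rm(S)$ are $\sum_{j\ne i}K_{ij}S_j$. From $K_{ij}+\ell\ge0$ and $2S_iS_j\le|S|^2$ for $i\ne j$ we get
\begin{equation}\label{lich}
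\Box|S|\le(\Sc+C\ell)|S|,\qquad\Box(S_1)_+\le\Sc\,(S_1)_++C\ell|S|.
\end{equation}

\begin{lemm}\label{heat}
The following hold on every smaller concentric ball, for $t\le c\varrho^2$.
\begin{itemize}
\item[(a)] If $\Box u=0$ on $B$ and $u\to f$ uniformly on smaller balls as $t\searrow0$, then
\[ |u(x,t)|\le C\sup_Be^{-D(x,\cdot)/\sqrt t}|f|+Ce^{-c\varrho/\sqrt t}\sup|u|. \]
\item[(b)] If also $f$ is $1$-Lipschitz for $D$ and $|u|\le C\varrho$, then $|u-f|\le C\sqrt t$ and $|\nabla^ku|\le C_kt^{(1-k)/2}$ for $k\ge1$. Every Lipschitz $f$ is the initial value of a solution with $|u|\le\sup|f|$.
\item[(c)] If in {\rm(b)} the flow and $u$ are smooth up to $t=0$, with $\ell\le C\varrho^{-2}$ and $\nabla^2f\le C/\varrho$, then $\nabla^2u\le C/\varrho$.
\end{itemize}
\end{lemm}

\begin{proof}
Take $\sigma$ centred at $x$. For large $C$ the function $\exp((\sigma+C\sqrt{t'})/\sqrt t)$ is a supersolution for $t'\le t$, and the maximum principle gives (a). Applying (a) to $u-f(x)$ and using interior estimates gives the bounds in (b). The same barrier applies to Dirichlet problems started at a time $s>0$, and letting $s\to0$ gives existence.

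For (c) take $\varrho=1$ and $S=\nabla^2u$. By (b) and \eqref{lich}, the function $w=1+(S_1)_+$ satisfies $\Box w\le(\Sc+C/\sqrt t)w$. Apply Lemma \ref{sub}.
\end{proof}

\section{Removing singularities}\label{removing}

Fix an $n$-dimensional non-negatively curved cone $K=\R^k\times C(Y)$ without boundary, with vertex $o$, where $k\le n-2$ and $C(Y)$ contains no line. We call $\R^k\times\{\text{vertex}\}$ the \emph{spine}. If $k=n-2$, then $Y$ is a circle of length less than $2\pi$. In that case $K$ is the initial space of the product $E$ of $\R^{n-2}$ with a two-dimensional expander of positive curvature.

A set $Z\subset X$ is \emph{$\ep$-conical up to scale $r_0$} if $(X,d/r,y)$ is $\ep$-close to $(K,o)$ in the pointed Gromov--Hausdorff sense for all $y\in Z$ and $r\le r_0$. Rescale at points of $Z$ and let $\ep\to0$. Every limit point $y$ of $Z$ satisfies $(K,y)\cong(K,o)$. It therefore lies in the spine, since at other points the tangent cone of $K$ splits off $\R^{k+1}$.

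\begin{prop}\label{removal}
There is $\ep=\ep(K,v)>0$ with the following property. Let $W\subset X$ be open, let $Z$ be closed, and let $Z\cap W$ be $\ep$-conical up to some scale. If $k=n-2$, assume that $X$ has smooth regular part. Suppose that an $A$-flow over $W$ satisfies $t\ell\le\ep$ and attains $W\setminus Z$ with bound $L$. Then it attains $W$ with bound $CL$.
\end{prop}

In this section constants depend on $K$ and $v$, but not on $\ep$, which is chosen last.

\begin{lemm}\label{packing}
Let $Z$ be $\ep$-conical up to scale $1$, with $\ep$ small. If $b\le r\le c$, then a $b$-separated subset of $Z\cap B(p,r)$ has at most $C(r/b)^k$ points.
\end{lemm}

\begin{proof}
We may assume $p\in Z$. For $\ep$ and $c$ small there are points $p_1^\pm,\dots,p_k^\pm$, at distances much larger than $r$, which form an arbitrarily good $k$-strainer \cite{BGP} at every point of $B(p,r)$. Put $\Phi=(d(p_a^+,\cdot))_{a\le k}$. It is enough to show that $|\Phi(y)-\Phi(y')|\ge d(y,y')/2$ on $Z\cap B(p,r)$.

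If not, take counterexamples with $\ep,c\to0$, and rescale at $y$ by $d(y,y')$. The limit is $K$, and $y'$ tends to a unit vector in the spine. The geodesics from $y$ to $p_a^\pm$ converge to $k$ orthogonal lines, which span the spine. The limits of $d(p_a^\pm,\cdot)-d(p_a^\pm,y)$ are bounded above by the two Busemann functions of the $a$-th line, and by the strainer property their sum is zero. So $\Phi-\Phi(y)$ converges to orthonormal coordinates on the spine, a contradiction.
\end{proof}

Let $0<\de\le\ep$. We say that $(H_\de)$ \emph{holds at $p$} in the following situation.
\begin{itemize}
\item $X$ has curvature $\ge-\de^4$ and satisfies the volume bound for $r\le\de^{-2}$. If $k=n-2$, it has smooth regular part.
\item $Z\cap B(p,1/\de)$ is $\ep$-conical up to scale $\de^{-2}$.
\item We have an $A$-flow over $B(p,1/\de)$ on $(0,1]$, with $t\ell\le\de$, which attains $B(p,1/\de)\setminus Z$ with bound $\de^4$.
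\end{itemize}
After rescaling a time $t\le1/4$ to one, $(H_\de)$ then holds at every point of $B(p,1/(2\de))$.

Assume $(H_\de)$, and put $\rho=\min(1,d(\cdot,Z))$ and $N=n+4$. Lemma \ref{ell}, applied on balls of radius $\rho/2$, gives
\begin{equation}\label{tube}
\ell\le C\de^4+\frac{C\de}t\Big(1+\frac\rho{\sqrt t}\Big)^{-N}\qquad\text{over }B(p,0.9/\de).
\end{equation}
By Lemma \ref{packing} and \eqref{coarse}, over each unit ball in this region
\begin{equation}\label{tubevol}
\vol_t\{\rho\le r\}\le Cr^2\quad\text{for }r\ge\sqrt t,\qquad\text{and hence}\qquad\int\ell\,d\!\vol_t\le C\de.
\end{equation}
Let $\nu_s$ be the measure giving mass $s^{(n-2)/2}$ to each point of a maximal $\sqrt s$-separated subset of $Z\cap B(p,1/\de)$. By Lemma \ref{packing},
\begin{equation}\label{density}
\nu_s(B(q,r))\le Cr^ks^{(n-2-k)/2}\qquad(r\ge\sqrt s).
\end{equation}
Let $e^{-1/\de}\le s\le\de$ and $\pi x=p$. We apply Lemma \ref{sub} to $\ell$ with $a=C\de/t$. In this range of $s$ the factor $s^{-C\de}$ is bounded. Using \eqref{tube}, and assigning each point near $Z$ to a nearest point of the net, we obtain
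\begin{equation}\label{persist}
\begin{split}
\ell(x,1)&\le C\int_{\pi^{-1}B(p,1/(2\de))}\ell\,e^{-d(p,\cdot)}\,d\!\vol_s+C\de^2\\
&\le C\de\int e^{-d(p,\cdot)}\,d\nu_s+C\de^2 .
\end{split}
\end{equation}

For $k=n-2$ we also need to compare the flow with the volume ratios of $X$. Put $d_y=d(y,\cdot)$, $\Psi(f)=\exp(-\sqrt{1+2f})$, and
\[ \theta_y(r)=r^{-n}\int_X\Psi\Big(\frac{d_y^2}{2r^2}\Big)d\cH^n,\qquad\beta_y(r)=-r\theta_y'(r)+C_0\de^2, \]
where $C_0$ is fixed by the next lemma. On a cone with vertex $y$, the function $\theta_y$ is constant. It is essential that the following estimate is linear in $\beta_y$.

\begin{lemm}\label{defect}
There is $C_0$ such that the following holds. Let $k=n-2$, and assume $(H_\de)$ at $y\in Z$. Then $\beta_y(1)\ge0$, and over $B(y,1/(2\de))$ there is a solution of $\Box u_y=0$ with $|u_y-d_y^2/2|\le C(1+d_y)\sqrt t$, such that
\[ T_y:=g+2t\Ric-\nabla^2u_y \]
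satisfies $|\nabla T_y|(\cdot,1)\le C(\Lambda)\beta_y(1)$ over $B(y,\Lambda)$, for all $\Lambda\le1/(20\de)$.
\end{lemm}

\begin{proof}
Put $f=d_y^2/2$. Lemma \ref{heat} gives $u=u_y$ with the stated bound, and with $|\nabla u|+\sqrt t\,|T|\le C(1+d_y)$. Let $T_-$ be the negative part of the lowest eigenvalue of $T=T_y$.

\emph{Step 1: $T_-\le C(\de)/\max(\rho,\sqrt t)$.}
Fix $q\notin Z$ and write $\rho=\rho(q)$. Only times $t\le c\rho^2$ need attention. Over $B(q,\rho/2)$ the map $\pi$ is a homeomorphism, and $\ell\le C\rho^{-2}$ by \eqref{tube}. On $B(q,\rho/200)$,
\[ d_y=\min\{d_y(q')+d(q',\cdot):\ d(q,q')=\rho/100\}. \]
Replace $d(q',\cdot)$ by $d_s(q',\cdot)$, take half the square, and mollify as in \cite{GW}. By Hessian comparison this gives smooth functions $f_s$ with $|\nabla f_s|\le C(\de)$ and $\nabla^2f_s\le C(\de)/\rho$ for $g(s)$, and $f_s\to f$ uniformly as $s\to0$. Add to $u$ the solution of a Dirichlet problem with data $f_s-u(s)$ at time $s$. The resulting solutions start from $f_s$ and converge to $u$. Lemma \ref{heat}(c), for the flow started at time $s$ with $D=d_s$, gives $\nabla^2u\le C(\de)/\rho$ over $q$. Since $t\Ric$ is bounded, Step 1 follows.

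\emph{Step 2: the initial mass of $T$.}
By (F4) the flow is smooth up to time zero over $X_\reg\setminus Z$. At almost every point of this set, the semiconcave function $f$ has a second order Taylor expansion. At such a point $\nabla u\to\nabla f$ and $\nabla^2u\to\nabla^2f$: subtract the solution starting from the Taylor polynomial, and use Lemma \ref{heat}(a) and interior estimates. Moreover $\nabla^2f\le(1+\de^2)g_0$ there, by triangle comparison in $X$.

By Step 1 and \eqref{tubevol}, the functions $T_-$ are uniformly integrable as $t\to0$. By \eqref{coarse}, no volume concentrates on the closed null set $Z\cup(X\setminus X_\reg)$. Let $\tilde\Psi$ be $\Psi$, cut off between the values of $f$ at distances $1/(4\de)$ and $1/(3\de)$. Then
\[ \limsup_{t\searrow0}\int\tilde\Psi(u)\,T_-\,d\!\vol_t\le C\de^2. \]
On the other hand, integration by parts and bounded convergence give
\begin{align*}
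\int\tilde\Psi(u)\tr T\,d\!\vol_t&=\int\Big((n+2t\Sc)\tilde\Psi(u)+\tilde\Psi'(u)|\nabla u|^2\Big)d\!\vol_t\\
&\longrightarrow\int_X\big(n\tilde\Psi(f)+2f\tilde\Psi'(f)\big)d\cH^n=-\theta_y'(1)+O(\de^2).
\end{align*}
Take $\varphi$ from Lemma \ref{weight}, centred over $y$, with $r=1$ and $\varrho=1/(8\de)$. Put $m(t)=\int|T|\varphi\,d\!\vol_t$. Since $|T|\le\tr T+2nT_-$, we get
\[ 0\le\limsup_{t\searrow0}m(t)\le C\big(-\theta_y'(1)+C\de^2\big). \]

\emph{Step 3: propagation.}
By \eqref{phi}, \eqref{mass} and \eqref{lich},
\[ m'\le\frac C{\sqrt t}\,m+C\int\ell\,|T|\,\varphi+C\de^2. \]
For $t\le\de^4$ the integral is at most $C/\sqrt t$, by \eqref{tubevol}, so it contributes at most $C\de^2$ in total. For $t\ge\de^4$ it is at most $\de m/t$, which produces the bounded factor $\de^{-C\de}$. So for large $C_0$ we have $m\le C\beta_y(1)$ on $(0,1]$. The mean value inequality and interior estimates finish the proof.
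\end{proof}

\begin{lemm}\label{improve}
If $\ep$ is small, then $(H_\de)$ at $p$ implies $\ell(x,1)\le\de/2$ for $x$ over $p$.
\end{lemm}

\begin{proof}
If $k\le n-3$, take $s=\de$ in \eqref{density} and \eqref{persist}. This gives $\ell(x,1)\le C\de^{3/2}$.

Let $k=n-2$, and suppose that $\ell(x,1)>\de/2$. Put $s=e^{-1/\de}$ and $\nu=\nu_s$, and let $t\in[\sqrt s,\de]$. The first line of \eqref{persist} gives $\int\ell\,e^{-d(p,\cdot)}d\!\vol_t\ge c\de$. By \eqref{tube} and \eqref{tubevol} there is a constant $\Lambda$ such that at least half of this amount comes from $\{d(p,\cdot)\le\Lambda,\ \rho\le\Lambda\sqrt t\}$. This set has volume at most $Ct$, and $\ell\le\de/t$. So there is $c_1>0$ such that
\[ H_t:=\{d(p,\cdot)\le\Lambda,\ \rho\le\Lambda\sqrt t,\ t\ell\ge c_1\de\}\quad\text{satisfies}\quad\vol_tH_t\ge c_1t. \]

We claim that there are constants $\Lambda'$ and $\eta>0$ such that, for all $x'\in H_t$,
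\begin{equation}\label{claim}
\int_{B(\pi x',\Lambda'\sqrt t)}\beta_y(\sqrt t)\,d\nu(y)\ge\eta\,\de\,t^{(n-2)/2}.
\end{equation}
Rescale so that $t=1$. The rescaled $s$ still lies in $[e^{-1/\de},\de]$. Hence \eqref{persist} at $x'$ and \eqref{density} give $\nu(B(\pi x',\Lambda'))\ge2c_2$ for suitable constants $\Lambda'$ and $c_2>0$. If \eqref{claim} fails, then the set
\[ Z'=\{y\in Z\cap B(\pi x',\Lambda'):\ \beta_y(1)\le\eta\de/c_2\} \]
has $\nu(Z')\ge c_2$.

We next show that, for small $\ep$, any subset $Z'$ of $Z\cap B(\pi x',\Lambda')$ with $\nu(Z')\ge c_2$ contains points $y_0,\dots,y_{n-2}$ such that the functions $b_a=u_{y_a}-u_{y_0}$, $1\le a\le n-2$, satisfy
\begin{equation}\label{gram}
\det\big(\langle\nabla b_a,\nabla b_{a'}\rangle\big)\ge c_3\quad\text{and}\quad\Sc\ge c_3\qquad\text{at }(x',1).
\end{equation}
Here $c_3>0$ does not depend on $\eta$. Consider any sequence of such data with $\ep\to0$. Since $\rho(x')$ was at most $\Lambda\sqrt t$, a subsequence converges to a complete $A$-flow over $K$, and the limit has $\ell=0$. It attains the complement of the spine, by \eqref{tube} and Remark \ref{limits}. By Lemma \ref{identify} and (F3) it is $E$. The measures $\nu|_{Z'}$ subconverge to a non-zero measure on the spine. By \eqref{density} this measure has bounded density, so its support contains $n-1$ affinely independent points. Choose $y_a\in Z'$ converging to them. The $b_a$ converge to solutions of the heat equation on $E$ of polynomial growth, whose initial values are affine functions on $\R^{n-2}$ with independent gradients. By Lemma \ref{heat}(a) with $\varrho\to\infty$, the limits are these affine functions. As $\Sc>0$ on $E$, \eqref{gram} follows.

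For the set $Z'$ above, $\nabla^2b_a=T_{y_0}-T_{y_a}$, so Lemma \ref{defect} gives $|\nabla^3b_a|\le C\eta\de$ at $(x',1)$. By the Ricci identity $|\Rm(\cdot,\cdot)\nabla b_a|\le C\eta\de$. Let $\omega$ be the unit bivector orthogonal to all the $\nabla b_a$. By \eqref{gram},
\[ \Rm=\lambda\,\omega\otimes\omega+O(\eta\de)\qquad\text{with }\lambda>0. \]
Thus $\ell(x',1)\le C\eta\de$. For small $\eta$ this contradicts $x'\in H_t$, and \eqref{claim} is proved.

Integrate \eqref{claim} over $H_t$. For each $y$, the set of $x'$ with $d(\pi x',y)<\Lambda'\sqrt t$ has volume at most $Ct^{n/2}$. Hence
\[ \int_{B(p,\Lambda+1)}\beta_y(\sqrt t)\,d\nu(y)\ge c\de . \]
Now integrate against $dt/t$ over $[\sqrt s,\de]$. This interval has logarithmic length between $1/(3\de)$ and $1/(2\de)$. Since $\nu(B(p,\Lambda+1))\le C$, we obtain
\[ c\le C\sup_{y\in Z\cap B(p,\Lambda+1)}\big|\theta_y(s^{1/4})-\theta_y(\de^{1/2})\big|+C\de . \]
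As $\ep\to0$, both values of $\theta_y$ tend uniformly to the value for $(K,o)$, by volume convergence and volume comparison. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{removal}]
Fix $p\in Z\cap W$. After scaling up, we may assume that $B(p,2)\subset W$, $T\ge1$, $L\le1$, and that $Z\cap W$ is $\ep$-conical up to scale $1$. Put $\de_j=2^{-j}\ep$ and $r_j=1-\sum_{i<j}\de_i$. We claim that $t\ell\le\de_j$ over $B(p,r_j)$ for $t\le\de_j^4$. This holds for $j=0$. If it holds for $j$, then after rescaling any $t\le\de_j^4$ to one, $(H_{\de_j})$ holds at each point of $B(p,r_{j+1})$. Lemma \ref{improve} then gives the claim for $j+1$.

Hence $\ell\le Ct^{-3/4}$ over $B(p,1/2)$. By Lemma \ref{ell}, $\ell\le CL+o(1)$ where $d(\cdot,Z)\ge t^{2/5}$. The remaining set has volume $O(t^{4/5})$, so the integral of $\ell$ over it tends to zero as $t\to0$. Lemma \ref{sub}, with the integrable coefficient $a=Ct^{-3/4}$ and $s\to0$, now gives $\ell\le CL+Ct$ over $B(p,1/4)$. Lemma \ref{identify} completes the proof.
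\end{proof}

\section{Rescaling}\label{rescaling}

We first show that a cone which is smoothable away from its spine can be flowed.

\begin{prop}\label{cones}
Let $K=\R^k\times C(Y)$ be as in Section \ref{removing}, with $Y$ simply connected if $\dim Y\ge2$. If the complement of the spine is $0$-smoothable, then $K$ is the initial space of a model flow $E$.
\end{prop}

\begin{proof}
We may assume $m=\dim Y\ge2$. Write $W_j=\R^j\times(C(Y)\setminus\{\text{vertex}\})$. We obtain smooth approximations of $W_{k-1},\dots,W_0$ and then of $Y$ by passing to level sets. Suppose that $M_i$ converges to $W_j$, with $\ell\to0$ over compact sets. Distances to sets will be measured using only paths over a slowly growing exhaustion of $W_j$.

If $j\ge1$, let $f$ be the first Euclidean coordinate, and put $\lambda=0$. If $j=0$, let $f=r^2/2$, where $r$ is the distance to the vertex, and put $\lambda=1$. We claim that there are smooth, locally uniformly Lipschitz functions $f_i\to f$ with
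\begin{equation}\label{hess}
\int|\nabla^2f_i-\lambda g_i|\to0\qquad\text{over compact sets.}
\end{equation}

For $j\ge1$, let $f_i^\pm+b$ be the distance to the part of $M_i$ over a large compact piece of $\{f=\mp b\}$. Minimising geodesics converge to segments parallel to the first axis, so they stay over a compact set. If $b\to\infty$ slowly, then $f_i^\pm\to\pm f$ and $\nabla^2f_i^\pm\le o(1)$. The sum $f_i^++f_i^-$ is uniformly small and semiconcave, so its gradient is small. Hence its Laplacian, tested against a Lipschitz cut-off function, tends to zero. The upper Hessian bounds then give \eqref{hess} for $f_i^+$, in the sense of measures.

For $j=0$, let $f_i=r_i^2/2$, where $r_i-b$ is the distance to the part over $\{r\le b\}$ and $b\to0$ slowly. Then $\nabla^2f_i\le(1+o(1))g_i$ and $|\nabla f_i|^2=2f_i$. For $\chi\in C_c^\infty(0,\infty)$, volume convergence gives
\[ \int\chi(f_i)(m+1-\Delta f_i)=\int\big((m+1)\chi(f_i)+2f_i\chi'(f_i)\big)\to0, \]
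since the limit is $\cH^m(Y)\int_0^\infty(r^{m+1}\chi(r^2/2))'dr$. Again \eqref{hess} follows. In both cases we mollify as in \cite{GW}, which keeps the upper Hessian bounds up to $o(1)$.

Fix a compact region, and flow $M_i$ over a neighbourhood of it for a uniform time, using (F1). Solve $\Box u_i=0$ with initial and boundary values $f_i$. By Lemmas \ref{sub}, \ref{ell} and \ref{heat}, with \eqref{lich} and \eqref{hess}, for each fixed small $t$
\[ \ell+|\nabla^2u_i-\lambda(g+2t\Ric)|\le Ct+o(1),\qquad|u_i-f_i|\le C\sqrt t . \]
Let $t_i\to0$ slowly. Then $g_i(t_i)$ still converges to the region, $u_i\to f$, and $(\lambda-o(1))g\le\nabla^2u_i\le(C\lambda+o(1))g$.

As the Hessians are bounded, $|\nabla u_i|\to1$ on $\Sigma_i=\{u_i=\lambda/2\}$. By the Gauss equation, $\Rm(\Sigma_i)-(\lambda-o(1))\I\in\cC$. Projecting a geodesic of small length $l$ with endpoints in $\Sigma_i$ to $\Sigma_i$ along $\nabla u_i$ increases its length by a factor at most $1+Cl$. So $\Sigma_i$, with its intrinsic metric, converges to $\{f=\lambda/2\}$ with its intrinsic metric. This level set is $W_{j-1}$ if $j\ge1$, and $Y$ if $j=0$.

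After $k+1$ steps and a small rescaling, we have closed manifolds $Y_i\to Y$ with $\Rm-\I\in\cC$. They are simply connected by Perelman's stability theorem \cite{Ka2}, and hence diffeomorphic to $S^m$ \cite{Ha82,BW,BS}. By (F5), each $C(Y_i)$ is the initial space of a model flow of dimension $m+1$, with a uniform lower volume ratio. Pass to the limit and take the product with $\R^k$.
\end{proof}

From now on $X$ is as in Theorem \ref{main} and satisfies (i), and $L_0$ is the constant of Corollary \ref{selfimprove}.

\begin{lemm}\label{baire}
Let $U\supset X_\reg$ be open and $L_0$-smoothable, and let $Z=X\setminus U$ be non-empty. There is $z\in Z$ such that $K=T_zX$ is the initial space of a model flow $E$, and
\begin{equation}\label{osgood}
(X,d/r_i,y_i)\to(K,o)\qquad\text{whenever }Z\ni y_i\to z\text{ and }r_i\to0.
\end{equation}
\end{lemm}

\begin{proof}
The maps $F_r(y)=(X,d/r,y)$ from $Z$ to the space of pointed spaces are continuous, and converge pointwise as $r\to0$. For each $j$, the closed sets
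\[ Z_{jl}=\{y\in Z:\ d_{GH}(F_r(y),F_{r'}(y))\le1/j\text{ for all }r,r'\le1/l\} \]
cover $Z$. By Baire's theorem there is a point $z$ which, for every $j$, lies in the relative interior of some $Z_{jl}$. This gives \eqref{osgood}.

Since $z$ is singular and $X$ has no boundary, $K$ has the form fixed in Section \ref{removing}, and $Y$ is an iterated space of directions of $X$. Under blow-up at $z$ all limit points of $Z$ lie in the spine. So rescaled approximations of $U$ show that the complement of the spine is $0$-smoothable. By (i), Proposition \ref{cones} applies.
\end{proof}

\section{Short time existence}\label{existence}

\begin{prop}\label{extend}
In the setting of Lemma \ref{baire}, the set $U\cup B(z,r)$ is $L_0$-smoothable for some $r>0$.
\end{prop}

\begin{proof}
Let $\ep$ be given by Proposition \ref{removal}, and put $d_Z=d(\cdot,Z)$. Take any $r_i\to0$ and any open sets $W_i\Subset U\cup B(z,r_i)$. Choose $\eta_i\to0$ with $B(W_i,5\eta_i)\subset U\cup B(z,r_i)$. Put $T_i=\eta_i^4/2$, and let $s_i\in(0,T_i)$ be arbitrary. We suppress the index $i$; the symbols $o(\cdot)$, $O(\cdot)$ and $\ll$ refer to $i\to\infty$.

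\smallskip
\emph{Claim.} For large $i$ there is an $A$-flow over $B(W,\eta)$ on $[s,T]$ with $t\ell\le\ep$. Over $B(W,\eta)\cap\{d_Z>s^{1/4}\}$ it extends back to time zero as a uniformly controlled flow, and starts from an $s$-approximation with $\ell\le L_0+1$.

\smallskip
\emph{Step 1: the metric at time $s$.}
We identify the manifold underlying $E$ with $K$, and write $g_E(t)$ for its metrics. By \eqref{osgood} we can choose
\[ \sqrt s\ll\lambda\ll\varrho\ll s^{1/4} \]
and, for each $y\in Z\cap B(z,r)$, a pointed $o(\sqrt s)$-Gromov--Hausdorff approximation $\phi_y:B_K(o,\varrho)\to B(y,\varrho)$.

Take an $e$-approximation of $B(W,4\eta)\cap\{d_Z>\lambda/4\}\Subset U$ with $\ell\le L_0+1$. Choose $e\le s$ so small that its balls of radius $\lambda/10$ have volume ratio at least $v/2$. By (F1) at scale $\lambda/10$, we can flow the part over $B(W,3.5\eta)\cap\{d_Z>\lambda\}$ up to time $s$. Rescaled by $1/s$, these flows have $\ell\to0$. By Remark \ref{limits} they subconverge to model flows coming out of the corresponding blow-ups of $X$. In the language of Appendix \ref{B}, the slices at time $s$ are canonical over the $\lambda$-neighbourhood of $B(W,3\eta)\cap\{d_Z\ge3\lambda\}$.

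The rest of $B(W,3\eta)$ is covered by balls $B(y,4\lambda)$, with $y$ in a $\lambda$-separated subset of $Z\cap B(z,r)$. The piece $(B_K(o,6\lambda),g_E(s),\phi_y)$ is canonical over $B(y,5\lambda)$. Divide the centres into $C(n)$ families, each $100\lambda$-separated, and apply Lemma \ref{glue}(b) once for each family. We obtain $(M,g(s),\pi)$ which is canonical over $B(W,3\eta)$, and which agrees over $\{d_Z\ge10\lambda\}$ with the slice constructed first. By \eqref{model}, conditions (A1)--(A3) and $s\ell\le\ep$ hold over $B(W,2\eta)$ at time $s$.

\smallskip
\emph{Step 2: continuation.}
Put $t_j=(1+c)^js$ and $W^j=B(W,2\eta-t_j^{1/4})$, with $c=c(n,A)$ small. Suppose that $t_j<T$ and that we have an $A$-flow over $W^j$ on $[s,t_j]$ with $t\ell\le\ep$. The last statement of (F2) continues it to time $t_{j+1}$, with $|\Rm|\le C/t_j$, after we remove a boundary layer of width $C\sqrt{t_j}$. The gap between $W^{j+1}$ and $X\setminus W^j$ is at least $c't_j^{1/4}$, which is $\gg\sqrt{t_j}$ and $\gg\varrho$.

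We show that for large $i$, and all $j$, the result is an $A$-flow over $W^{j+1}$ with $t\ell\le\ep$. Otherwise, along a subsequence, one of these conditions fails for a first $j$, near a point $p\in W^{j+1}$, at a time in $[t_j,t_{j+1}]$. After passing to a further subsequence, one of three cases occurs.

\emph{Case 1: $\sqrt{t_j}+d_Z(p)=O(\lambda)$.} Let $y\in Z$ be nearest to $p$. Lemma \ref{glue}(a) identifies $B_K(o,\varrho/2)$ with a subset of $M$. There $g(s)-g_E(s)=o(1)$ in all scale invariant norms, and $\pi$ is within $o(\sqrt s)$ of $\phi_y$. Interpolate to get a complete metric which equals $g(s)$ on $B_K(o,\varrho/4)$ and $g_E(s)$ outside $B_K(o,\varrho/3)$.

By (F6), the Ricci--DeTurck flow from this metric stays $o(1)$-close to $g_E(t)$. By interior estimates this holds in all scale invariant norms. The DeTurck vector field is therefore $o(t^{-1/2})$. Since $g_E(t)$ is non-increasing, the DeTurck diffeomorphisms move points by $o(\sqrt t)$ with respect to $g_E(t)$. So the associated Ricci flow $\tilde g(t)$ is controlled for the distance of $K$. It has $t\ell=o(1)$, and it satisfies \eqref{model} up to scale invariant errors $o(1)$, for points at distance $O(\sqrt t)$.

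By Lemma \ref{unique}, $|g-\tilde g|+t|\Rm-\widetilde{\Rm}|\le Ct/\varrho^2=o(1)$ on $B_K(o,\varrho/10)$ for $t\le t_{j+1}$. As $A=2A_0$, none of the conditions fails near $p$.

\emph{Case 2: $d_Z(p)\gg\sqrt{t_j}+\lambda$.} Let $b=\frac14\min(d_Z(p),c't_j^{1/4})$, so that $b\gg\sqrt{t_j}$. Over $B(p,b)$ we have a controlled flow on $[0,t_j]$, starting from the approximation of Step 1. Lemma \ref{ell} gives $\ell\le Cb^{-2}$ on a smaller ball. Rescale by $1/t_j$. By Remark \ref{limits} the limit on $(0,1]$ is a model flow, and $\pi$ identifies its initial space with the blow-up of $X$. The limit is complete with bounded curvature on $[1,1+c]$, so it is a model flow on $(0,1+c]$. By \eqref{model}, none of the conditions fails near $p$.

\emph{Case 3: $\sqrt{t_j}\gg\lambda$ and $d_Z(p)=O(\sqrt{t_j})$.} Rescale by $1/t_j$. By \eqref{osgood} the limit on $(0,1]$ is a complete $A$-flow over $K$ with $t\ell\le\ep$. The set $\{d_Z\le10\lambda\}$ converges into the spine. So by Lemma \ref{ell} and Remark \ref{limits}, the limit attains the complement of the spine with bound $0$. Proposition \ref{removal} applies to $K$ and its spine; note that $K_\reg$ is open and flat if $k=n-2$. Thus the limit attains $K$ with bound $0$. Lemma \ref{ell} on arbitrarily large balls gives $\ell=0$. The limit is a model flow, and we conclude as in Case 2.

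This proves the Claim.

\smallskip
\emph{Step 3: conclusion.}
The sequences $r_i$, $W_i$, $s_i$ were arbitrary. Hence for every sufficiently small $r$, and every open $W\Subset U\cup B(z,r)$, there are $\eta$ and $T$ such that the conclusion of the Claim holds for all $s<T$. By \eqref{osgood} we may also assume that $Z\cap B(z,r)$ is $\ep$-conical up to scale $r$.

Let $s\to0$. We obtain an $A$-flow over $W$ on $(0,T]$ with $t\ell\le\ep$. By Lemma \ref{ell}, Remark \ref{limits} and Corollary \ref{selfimprove}, it attains $W\setminus Z$ with bound $L_0$. By Proposition \ref{removal} it attains $W$, and by Corollary \ref{selfimprove} again it does so with bound $L_0$. Its time slices are the required approximations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i). The set $X_\reg$ is $L_0$-smoothable, and so is the union of any chain of $L_0$-smoothable open sets. By Zorn's lemma there is a maximal such set $U\supset X_\reg$, and Proposition \ref{extend} shows that $U=X$. So $X$ is a non-collapsed limit of closed manifolds with $\ell\le L_0+o(1)$.

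Flow these manifolds by (F1), and pass to the limit using (F2). We obtain a Ricci flow on a manifold homeomorphic to $X$ which satisfies (b), (c) and $\ell\le CL_0$. Statement (d) follows from (F4), since isometries between smooth Riemannian manifolds are smooth.

It remains to prove (a) for $\kappa>0$. Let $\mu\ge0$ be the largest function with $\Rm-\mu\I\in\cC$. The reaction term $Q$ in the evolution of $\Rm$ satisfies
\[ Q(\Rm^*+\mu\I)=Q(\Rm^*)+2\mu\Ric(\Rm^*)\wedge\mathrm{id}+(n-1)\mu^2\I, \]
see \cite{BW}. Taking $\Rm^*=\Rm-\mu\I$ and using the invariance of $\cC$, we get $\Box\mu\ge0$. Since $\Sc\ge0$, the integral $\int(\kappa-\mu)_+\,d\!\vol_t$ is non-increasing. By (d) and volume convergence it tends to zero as $t\searrow0$. Hence $\mu\ge\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
The first statement is (a). Under the second assumption, (d) shows that the function $\mu$ above is positive somewhere for all small $t$. By the strong maximum principle it is positive everywhere. Now apply \cite{Ha82,BW,BS}.
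\end{proof}

\begin{proof}[Proof of Corollary \ref{soliton}]
By Theorem \ref{main}, $X$ is a limit of simply connected manifolds with curvature operator at least one. As at the end of the proof of Proposition \ref{cones}, $C(X)$ is the initial space of a model flow $h(t)$. By \eqref{model} the asymptotic cone of $h(1)$ is $C(X)$. The theorem of Schulze and Simon \cite{SS}, applied to $h(1)$, gives an expanding gradient soliton coming out of $C(X)$. Uniqueness is (F3).
\end{proof}

\appendix
\section{A local uniqueness estimate}\label{A}

The following lemma localises Kotschwar's energy argument \cite{Ko}.

\begin{lemm}\label{unique}
Let $g(t)$ and $\tilde g(t)$, $t\in[s,T]$, be Ricci flows near $B_D(x_0,\varrho)$ with $g(s)=\tilde g(s)$. Assume that one of them is controlled on this ball, and that both satisfy $|\nabla^k\Rm|\le C_kt^{-1-k/2}$. Then
\[ |g-\tilde g|+t|\Rm-\widetilde{\Rm}|\le Ct/\varrho^2\qquad\text{on }B_D(x_0,\varrho/2),\quad t\le c\varrho^2, \]
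with constants independent of $s$.
\end{lemm}

\begin{proof}
Let $g$ be the controlled flow, and take $\varrho=1$. Put $h=g-\tilde g$, $\Gamma=\nabla-\tilde\nabla$, $S=\Rm-\widetilde{\Rm}$, and $e=t^{-2}|h|^2+t^{-1}|\Gamma|^2+|S|^2$.

Suppose first that on $B_D(x,\rho)\times[s,t_1]$ the metrics are uniformly equivalent and $|\Gamma|\le C/\sqrt t$. The evolution equations in \cite{Ko} give
\begin{gather*}
|\partial_th|\le C|S|,\qquad|\partial_t\Gamma|\le C(|\nabla S|+\sqrt{e/t}),\\
|\partial_tS-\Delta S-\operatorname{div}V|\le C\sqrt e/t,\qquad|V|\le C\sqrt{e/t},
\end{gather*}
for a tensor $V$. Integrating by parts and absorbing the terms in $\nabla S$,
\[ \frac d{dt}\int e\varphi\le\frac Ct\int e\varphi+\int e\Big(\partial_t\varphi+C\frac{|\nabla\varphi|^2}\varphi\Big). \]
Take $\varphi$ from Lemma \ref{weight}. Since $e(s)=0$ and $e\le C/t^2$, Gronwall's inequality shows that the average of $t^2e$ over $B_t(x,\sqrt t)$ is $O((t/\rho^2)^N)$ for every $N$.

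The tensors $S$ and $S'=\nabla\Rm-\tilde\nabla\widetilde{\Rm}=\nabla S+\Gamma*\widetilde{\Rm}$ have scale invariant gradient bounds. Testing them against bump functions shows that $t|S|+t^{3/2}|S'|=O((t/\rho^2)^N)$ at $x$, for every $N$. Now $|\partial_t\Gamma|\le C(|S'|+t^{-3/2}|h|)$. Integrating in time at $x$ gives the same decay for $q:=|h|+\sqrt t\,|\Gamma|$.

To remove the assumption, let $t_j=2^js$, and suppose that $q\le1/2$ on $B_D(x_0,1-t_j^{1/4})\times[s,t_j]$. By the curvature bounds, the assumption holds on this ball up to time $t_{j+1}$. Apply the estimate with $\rho=t_{j+1}^{1/4}-t_j^{1/4}$. If $t_{j+1}$ is small, it gives $q+t|S|\le Ct\le1/2$ on the next ball, up to time $t_{j+1}$. The lemma follows by induction.
\end{proof}

\section{Gluing}\label{B}

Let $s_i\to0$ and $W_i\subset X$. We call a sequence $(M_i,g_i,\pi_i)$ \emph{canonical over $W_i$} if every sequence $p_i\in W_i$, along any subsequence of indices, has a further subsequence with the following properties. There are a model flow $(N,h(t))$ and embeddings $\Phi_i$ of an exhaustion of $N$ into $M_i$ such that
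\begin{itemize}
\item $s_i^{-1}\Phi_i^*g_i\to h(1)$ locally smoothly;
\item the maps $\pi_i\Phi_i$ realise the pointed Gromov--Hausdorff convergence of $(X,d/\sqrt{s_i},p_i)$ to the initial space $(N,d_0)$;
\item for each $r$, the set $\pi_i^{-1}B(p_i,r\sqrt{s_i})$ lies in the image of a fixed compact set for large $i$.
\end{itemize}
Such a sequence is also canonical over $B(W_i,r\sqrt{s_i})$ for each fixed $r$. We again suppress the index.

\begin{lemm}\label{glue}
{\rm(a)} Let $(M,g,\pi)$ and $(M',g',\pi')$ be canonical over $W$. Then there is a diffeomorphism $\psi$ from an open set containing $\pi^{-1}W$ to one containing $\pi'^{-1}W$, such that $d(\pi'\psi,\pi)=o(\sqrt s)$ and $\psi^*g'-g=o(1)$ in every scale invariant $C^k$ norm.

{\rm(b)} Let $\lambda\gg\sqrt s$. Let $M$ be canonical over $B(W,\lambda)$ and $M'$ over $B(W',\lambda)$. Then there is $M''$, canonical over $B(W\cup W',\lambda/20)$, which agrees with $M$ over the part of this set outside $B(W',\lambda)$.
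\end{lemm}

\begin{proof}
(a) At any sequence of base points, the two limiting model flows have the same initial space. By (F3), the identification of their initial spaces is a smooth isometry at time one. This gives local maps with the required properties on balls of radius any fixed multiple of $\sqrt s$. The errors are uniform, since the base points were arbitrary. On overlaps two such maps converge smoothly to the same isometry. Average them by the centre of mass, using a partition of unity at scale $\sqrt s$. The result is a local diffeomorphism with the same properties. It is injective, because two points with the same image have nearby projections and so lie in one chart. The statement about its image follows from the third property above.

(b) Put $\Omega=B(W\cup W',\lambda/10)$ and $f=d(\cdot,W')/\lambda$. Both sequences are canonical over $B(\Omega,\lambda/10)\cap\{0.25<f<0.8\}$. Let $\psi$ be given by (a) for this set. Let $P\subset M$ and $P'\subset M'$ be the open $\sqrt s$-neighbourhoods of the parts over $\Omega\cap\{f>0.3\}$ and $\Omega\cap\{f<0.7\}$ respectively. Identify $x\in P$ with $\psi(x)$ whenever $\psi(x)\in P'$.

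The points so identified lie in a compact subset of the domain of $\psi$. Hence the relation is closed in $P\times P'$, and the quotient $M''$ is a Hausdorff manifold. Interpolate between $g$ and $\psi^*g'$ near $f=1/2$, with a cut-off function at scale $\sqrt s$. Use $\pi$ on $P$, and $\pi'$ elsewhere. Near any sequence of base points the result is a perturbation of $M$ or of $M'$ by $o(1)$, and so it is canonical.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} R.~Bamler and E.~Cabezas-Rivas, preprint on Petrunin's smoothing conjecture (2026), as cited in \cite{FLS}.
\bibitem{BCW} R.~Bamler, E.~Cabezas-Rivas and B.~Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. \textbf{217} (2019), 95--126; arXiv:1707.03002.
\bibitem{BKMR} J.~Bertrand, C.~Ketterer, I.~Mondello and T.~Richard, \emph{Stratified spaces and synthetic Ricci curvature bounds}, Ann. Inst. Fourier \textbf{71} (2021), 123--173.
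\bibitem{BW} C.~B\"ohm and B.~Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. \textbf{167} (2008), 1079--1097.
\bibitem{BS} S.~Brendle and R.~Schoen, \emph{Manifolds with $1/4$-pinched curvature are space forms}, J. Amer. Math. Soc. \textbf{22} (2009), 287--307.
\bibitem{BGP} Yu.~Burago, M.~Gromov and G.~Perelman, \emph{A.~D.~Alexandrov spaces with curvature bounded below}, Russian Math. Surveys \textbf{47} (1992), 1--58.
\bibitem{CLL} P.-Y.~Chan, L.~Lavoyer and M.-C.~Lee, \emph{Weak stability of Ricci flow with almost WPIC1 curvature}, arXiv:2611.16910.
\bibitem{CLP} P.-Y.~Chan, M.-C.~Lee and L.~Peachey, \emph{Expanding Ricci solitons coming out of weakly PIC1 metric cones}, preprint (2024).
\bibitem{CZ} B.-L.~Chen and X.-P.~Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006), 119--154.
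\bibitem{De} A.~Deruelle, \emph{Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. \textbf{26} (2016), 188--249.
\bibitem{DSS1} A.~Deruelle, F.~Schulze and M.~Simon, \emph{On the regularity of Ricci flows coming out of metric spaces}, J. Eur. Math. Soc. \textbf{24} (2022), 2233--2277.
\bibitem{DSS2} A.~Deruelle, F.~Schulze and M.~Simon, \emph{On the Hamilton--Lott conjecture in higher dimensions}, arXiv:2403.00708.
\bibitem{FLS} L.~Flower, M.-C.~Lee and F.~Schulze, \emph{Uniqueness of Ricci flows from singular initial data}, arXiv:2611.06814.
\bibitem{GS} P.~Gianniotis and F.~Schulze, \emph{Ricci flow from spaces with isolated conical singularities}, Geom. Topol. \textbf{22} (2018), 3925--3977.
\bibitem{GW} R.~Greene and H.~Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{12} (1979), 47--84.
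\bibitem{Ha82} R.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.
\bibitem{Ha} R.~Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. \textbf{117} (1995), 545--572.
\bibitem{Ho} R.~Hochard, \emph{Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below}, arXiv:1603.08726.
\bibitem{Ka} V.~Kapovitch, \emph{Regularity of limits of noncollapsing sequences of manifolds}, Geom. Funct. Anal. \textbf{12} (2002), 121--137.
\bibitem{Ka2} V.~Kapovitch, \emph{Perelman's stability theorem}, Surveys in Differential Geometry XI (2007), 103--136.
\bibitem{Ko} B.~Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. \textbf{22} (2014), 149--176.
\bibitem{La} L.~Lavoyer, \emph{Ricci flow from spaces with edge type conical singularities}, preprint (2023).
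\bibitem{LMPS} N.~Lebedeva, V.~Matveev, A.~Petrunin and V.~Shevchishin, \emph{Smoothing 3-dimensional polyhedral spaces}, Electron. Res. Announc. Math. Sci. \textbf{22} (2015), 12--19.
\bibitem{LT} M.-C.~Lee and L.-F.~Tam, \emph{Some local maximum principles along Ricci flows}, Canad. J. Math. \textbf{74} (2022), 329--348.
\bibitem{Pe} A.~Petrunin, \emph{Polyhedral approximations of Riemannian manifolds}, Turkish J. Math. \textbf{27} (2003), 173--187.
\bibitem{Ri} T.~Richard, \emph{Canonical smoothing of compact Aleksandrov surfaces via Ricci flow}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018), 263--279.
\bibitem{SS} F.~Schulze and M.~Simon, \emph{Expanding solitons with non-negative curvature operator coming out of cones}, Math. Z. \textbf{275} (2013), 625--639.
\bibitem{Si} M.~Simon, \emph{Ricci flow of non-collapsed three manifolds whose Ricci curvature is bounded from below}, J. Reine Angew. Math. \textbf{662} (2012), 59--94.
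\bibitem{ST} M.~Simon and P.~Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. \textbf{25} (2021), 913--948.
\end{thebibliography}
\end{document}
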